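\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[subsection]
\newtheorem*{Theo*}{Theorem}
\newtheorem{Lemm}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Coro}[Theo]{Corollary}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Bt}{\widetilde{\mathbf{B}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\ddr}{\mathbf{D}_{\dR}}
\newcommand{\bdr}{\mathbf{B}_{\dR}}
\newcommand{\nrig}{\mathbf{N}_{\mathrm{rig}}}
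\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\isom}{\xrightarrow{\sim}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pg}{(\varphi,\Gamma)}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Dfm}{Dfm}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}

\title[Rigidity of local $\varepsilon$-isomorphisms]{Rigidity of local $\varepsilon$-isomorphisms and big exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ishida and Nakamura showed that the big exponential map relates the de Rham $\eps$-isomorphisms of a de Rham $\pg$-module to those of its $p$-adic differential equation.
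We consider families of analytic Lubin--Tate $\pg$-modules of any rank, for any finite extension of $\Qp$.
We determine, up to a locally constant factor, all trivializations of their fundamental lines which respect base change and exact sequences.
Such trivializations exist, and one of them also respects duality.
Up to normalization, every one of them commutes with big exponential maps and interpolates the de Rham $\eps$-isomorphisms.
Thus the interpolation axiom of the local $\eps$-conjecture follows from its formal axioms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction/Notation}

Kato's local $\eps$-conjecture \cite{Kat93}, \cite{FK06} provides the local factors in the functional equation of his zeta isomorphisms.
At $p$, it asks for a trivialization of the determinant of cohomology of any family of $p$-adic representations, with prescribed values at the de Rham points.
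Nakamura extended it to $\pg$-modules over Robba rings \cite{Nak17a}.
Malcic, Steingart, Venjakob and Witzelsperger \cite{MSVW} extended it further to $F$-analytic Lubin--Tate $\pg$-modules, where $F/\Qp$ is finite.
We work in this last setting, which contains the cyclotomic one as the case $F=\Qp$, $\pi=p$.

Let $D$ be a family of rank $r$ of such modules over an affinoid algebra $A$.
As in \cite{MSVW}, we assume that it is \emph{of character type}: $\det D\cong\cR_A(\delta_D)\otimes_A\cL(D)$ for a character $\delta_D:F^\times\to A^\times$ and an invertible $A$-module $\cL(D)$, placed in degree $r$.
Let $\RG(D)$ be its analytic cohomology and put $\cH(D)=\mathrm{Det}_A(\RG(D)[1])$.
The fundamental line is $\Delta(D)=\cH(D)^{-1}\boxtimes\cL(D)$, and we view its trivializations as isomorphisms
\[ \eps(D):\cL(D)\isom\cH(D). \]
A \emph{system} is a choice of $\eps(D)$ for all $D$ which is compatible with isomorphisms, base change and exact sequences.
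We call two systems \emph{equivalent} if they differ by $\kappa^r\delta_D(a)$, for a constant $\kappa$ and some $a\in F^\times$.
This is the effect of changing the Haar measure and the additive character.
The conjecture predicts a unique system which is compatible with duality and equals the de Rham $\eps$-isomorphism $\eps^{\dR}(M)$ for de Rham $M$.

The twists of $D$ by the characters of $\Gamma$ form a family $\Dfm D$, whose invariants we mark by $\Iw$.
A \emph{modification} of rank $k$ is a subfamily $tD\subseteq D'\subseteq D$ with $D/D'$ projective of rank $k$ over $\cR_A/t$.
Let $i$ be the inclusion, $Q$ the characteristic polynomial of the Sen operator on $D/D'$, $w$ the weight function, and $\Omega$ the Lubin--Tate period.
The \emph{big exponential map} $\Exp(D',D):\Delta^{\Iw}(D')\to\Delta^{\Iw}(D)$ is given by $Q(w)^{-1}\det(i)$ on $\cH^{\Iw}$, and by $t^ke\mapsto(-\Omega)^{-k}e$ on $\cL$.
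A priori it is only meromorphic.

In the cyclotomic case, composing these maps and their inverses gives the isomorphism $\Exp(M):\Delta^{\Iw}(\nrig(M))\isom\Delta^{\Iw}(M)$ of Ishida and Nakamura \cite{IN23}, for de Rham $M$.
Their main theorem says that it respects $\eps^{\dR}$ at every de Rham twist.
Hence $\eps^{\Iw}(M)=\Exp(M)\circ\eps^{\Iw}(\nrig(M))$, provided that one side exists.
We prove the following.

\begin{Theo*}
Let $F$ be any finite extension of $\Qp$.
\begin{enumerate}
\item There is a system $\eps$, compatible with duality, such that for every modification of every family the map $\Exp(D',D)$ is an isomorphism and
\[ \eps^{\Iw}(D)=\Exp(D',D)\circ\eps^{\Iw}(D') \]
as trivializations of $\Delta^{\Iw}(D)$.
\item Every system is equivalent to $c\,\eps$, where $c(D)$ is a locally constant function on $\Sp A$ which is unchanged by modifications.
If $\Sp A$ is connected and $D$ has one de Rham or trianguline fibre, then $c(D)=1$.
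In the cyclotomic case, one fibre defined over a finite extension of $\Qp$ is enough.
\item Every system is equivalent to one which equals $\eps^{\dR}(M)$ for all de Rham $M$.
\end{enumerate}
\end{Theo*}

In particular $\eps^{\Iw}(M)$ and $\eps^{\Iw}(\nrig(M))$ always exist, and the formula of Ishida and Nakamura holds for every $F$, in families, and without the de Rham hypothesis.
The main point is the converse given by (2) and (3).
The big exponential maps, the $\Gamma$-factors and the Deligne--Langlands constants are all forced by base change and multiplicativity.
The local constancy in (2) is proved directly, without any density theorem for de Rham or trianguline points.

Part (2) gives uniqueness for all the families in Nakamura's conjecture.
For general $F$ it falls short of the uniqueness in \cite{MSVW} in one respect: we do not exclude a nontrivial constant $c$ on modules which cannot be deformed to de Rham or trianguline ones.
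We do not know whether such modules exist.
We do not discuss integral structures.

Earlier results on the conjecture include the following.
\begin{itemize}
\item Rank one representations were treated in \cite{Kat93}, and crystalline ones in \cite{BB08}, \cite{LVZ15}, \cite{BV19}.
\item Cyclotomic trianguline families were treated in \cite{Nak17a}, and rank two representations in \cite{Nak17b}, \cite{RJ18}.
\item For general $F$, the deformations of rank one and trianguline modules were treated in \cite{MSVW}. Perfectness of Iwasawa cohomology beyond that case is the subject of \cite{SS26}; we do not need it.
\end{itemize}

Our construction starts from Nakamura's proposal \cite[\S2.3]{Nak17b} to define $\eps$, in the \'etale case, by Colmez's multiplicative convolution \cite{Col10}.
Over the Robba ring the convolution has poles, which we cancel by the asymptotic series of a ratio of gamma functions.
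The interpolation uses the key lemma of \cite{IN23}, Berger's overconvergence theorem \cite{Ber16}, and Brauer induction as in \cite{Del73}.
For the rigidity, we turn the differential of $c$ into an extension of $\pg$-modules, and split it using characters near the boundary of weight space.

The paper is organized as follows.
In section \ref{2} we describe cohomology near that boundary.
In section \ref{3} we construct $\eps$ and prove (1).
In section \ref{4} we compute $\eps$ at de Rham modules.
In section \ref{5} we prove (2), which together with section \ref{4} gives (3).

\medskip
\textit{Notation.}
The coefficient field is $K=\Cp$.
Let $\pi$ be a uniformizer of $F\subset K$, and $q=|\pi|^{-1}$ the size of the residue field.
The Lubin--Tate group has coordinate $T$, logarithm $t$ and invariant derivation $\partial=d/dt$.
We fix a generator $u=(u_n)$ of its Tate module and a period $\Omega$.
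Then $\xi_a=\exp(a\Omega t)$ lies in $\cO_K[[T]]$ for $a\in\cO_F$, and $\Psi(a/\pi^n)=\xi_a(u_n)$ is an additive character of $F$.
Local constants are taken for the measure giving $\cO_F$ volume $1$, and uniformizers correspond to geometric Frobenius elements.

Put $\Gamma=\cO_F^\times$ and $\Gamma_n=1+\pi^n\cO_F$; we write $\sigma_a$ for $a\in\Gamma$ acting on a module.
Let $\cW$ and $\cT=\cW\times\Gm$ be the spaces of $F$-analytic characters of $\Gamma$ and $F^\times$.
Characters of $\Gamma$ are extended by $\pi\mapsto1$, and $\mu_\lambda$ is the unramified character $\pi\mapsto\lambda$.
The inclusion $F^\times\subset K^\times$ is written $x=\chi\mu_\pi$.
For an interval $I\subset(0,1)$ we put $I_n=I^{1/q^n}$.
All intervals are close to $1$, with endpoints in $p^{\Q}$.

\section{$\pg$-modules over Lubin--Tate Robba rings}\label{2}

In this section, we recall analytic cohomology and compute it near the boundary of $\cW$.

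\subsection{Review of analytic cohomology}

By \cite{ST01}, $\cO(\cW)$ is the distribution algebra of $\Gamma$, and the Dirac distributions span a dense subspace.
For $n\gg0$ the character variety of $\Gamma_n$ is the open unit disc, with a coordinate $Z_n$ for which $\exp(\pi^na)\in\Gamma_n$ is the function $\xi_a(Z_n)$.
We have
\[ Z_{n+1}=[\pi](Z_n),\qquad t(Z_n)=\hbar_nw,\qquad\text{where }\hbar_n=\pi^n/\Omega. \]
Put $V_n(I)=\{|Z_n|\in I\}\subset\cW$, so that $V_{n+1}(I)=V_n(I_1)$.

Each component of $\cW$ is a quotient of the Lubin--Tate disc by a finite subgroup, hence an open disc.
Translation by $\chi$ permutes the components transitively.
We fix a generator $Z\in\cO(\cW)$ of the ideal of the trivial character, with $Z=w+O(w^2)$ there, and put $Z_y(z)=Z(zy^{-1})$.

\begin{Lemm}\label{functions}
\begin{enumerate}
\item A unit on $\cW$ which takes the same value at almost all characters of finite order is constant.
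\item If $0\ne f\in\cO(\cT)$ satisfies $f(\delta x)=af(\delta)$ for a constant $a$, then $a\in F^\times$ and $f(\delta)$ is a constant multiple of $\delta(a)$.
\end{enumerate}
\end{Lemm}
\begin{proof}
A unit on an open disc is bounded, whereas a nonzero multiple of $w$ is not. This gives (1).
For (2), write $f=\sum_m\lambda^mf_m$ with $\lambda=\delta(\pi)$.
The distribution $f_m$ is killed by the function $\pi^m\chi-a$.
So it is zero unless $a\pi^{-m}\in\Gamma$, and then it is a multiple of a Dirac distribution.
\end{proof}

A \emph{family} over a $K$-affinoid algebra $A$ is a germ along $|T|=1$ of vector bundles $D$ on $\Sp A\times\{\rho\le|T|<1\}$, with an isomorphism $\phi^*D\cong D$ and a commuting continuous semilinear action of $\Gamma$ whose derivative is $F$-linear.
A \emph{module} is a family over $K$.
For a closed interval $I$, the sections $D^I$ over $|T|\in I$ form a Banach module over the ring $\cO_A(I)$ of functions there.
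The algebra $\cO(\cW)$ acts continuously on $D^I$, hence through $\cO(\cB)$ for some affinoid $\cB\subset\cW$.
We write $\nabla$ for the action of $w$; it is a connection over $t\partial$.

A vector bundle on the product of $\Sp A$ with a closed annulus or disc is free locally on $\Sp A$.
Indeed it is free over each Berkovich point, and a basis spreads out by compactness.
Our constructions are canonical, so we assume such bundles free when convenient.

The characteristic polynomial of $\nabla$ on the fibre of $D$ at a zero of $t$ does not depend on the zero.
Its roots are the \emph{weights} of $D$; the module $t\cR=\cR(x)$ has weight $1$.
By looking at leading terms, we see that a nonzero horizontal map $M\to M'$ forces $h-h'\in\Z_{\ge0}$ for some weights $h$ of $M$ and $h'$ of $M'$.
Put $D(1)=D\otimes\cR\,dt=D(x|x|)$ and $D^*=D^\vee(1)$.
The family $\Dfm D$ on $\Sp A\times\cW$ has fibre $D(y^{-1})$ at $y$.

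The analytic cohomology $\RG(D)$ is the Koszul complex of $(\phi-1,Z)$ on $D$.
It is perfect and commutes with base change \cite{Ste24}.
(That paper uses $Z_n$; our complex is a direct summand.)
A $1$-cocycle is a pair $(v,v')$ with $(\phi-1)v=Zv'$, and $H^1(D)=\Ext^1(\cR_A,D)$.

Let $\psi$ be the usual left inverse of $\phi$, and $\iota$ the inversion of $\Gamma$.
Under the residue pairing $\{\,,\}$ of $D$ with $D^*$, the adjoints of $\phi$ and $Z$ are $\psi$ and $Z^\iota$.
The Koszul complex of $(\psi-1,Z^\iota)$ also computes $\RG(D^*)$, and one obtains Tate duality $\RG(D^*)\cong\RG(D)^\vee[-2]$; see \cite[\S4]{MSVW}.
It can be checked on fibres, where the complexes are strict and of countable type, so that the Hahn--Banach theorem applies.

\subsection{The boundary of weight space}

Let $\hbar$ be a variable. Since $[\nabla,t]=t$, we can define operators $U_k$ by
\begin{equation}\label{U}
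\sum_{k\ge0}a^kU_k=e^{-at}e^{a(t+\hbar\nabla)}=\exp\Big(\frac{e^{\hbar a}-1-\hbar a}{\hbar}\,t\Big)\exp(\hbar a\nabla).
\end{equation}
For a function $\lambda$ and a section $f$ of $D$, put
\[ \lambda\diamond f=\sum_k(\partial^k\lambda)\,U_kf. \]
Each coefficient of $\hbar$ is a differential operator in $\lambda$, and $t^k\diamond f=(t+\hbar\nabla)^kf$.
Hence $\diamond$ is an $\cO_A(I)[[\hbar]]$-module structure on $D^I[[\hbar]]$, equal to the usual one modulo $\hbar$.

A series $\sum\hbar^mB_m$ of bounded multilinear maps is \emph{convergent} if $\|B_m\|\le C^{m+1}$ for some $C$.
For example $\diamond$ is convergent.
Identities between convergent series can be evaluated at $\hbar=\hbar_n$ for $n\gg0$.

The next statement is an explicit form of a known structure theorem (\cite[Theorem 3.1.1]{KPX14}, \cite{Ste24}).

\begin{Prop}\label{P}
For $n\gg0$ and $\hbar=\hbar_n$, the action of $\cO(\cW)$ on $(D^{I_n})^{\psi=0}$ extends to $\cO_A(V_n(I))$, with
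\[ \lambda(Z_n)\cdot\xi_1\phi^n(f)=\xi_1\phi^n(\lambda\diamond f)\qquad(\lambda\in\cO_A(I),\ f\in D^I). \]
If $(f_i)$ is a basis of $D^I$, then $(\xi_1\phi^n(f_i))$ is a basis of this module.
These modules glue to a vector bundle $P(D)$ of rank $r$ near the boundary of $\cW$.
\end{Prop}
\begin{proof}
We have $(D^{I_n})^{\psi=0}=\bigoplus_{a\in\Gamma/\Gamma_n}\sigma_a(\xi_1\phi^nD^I)$.
An element $\gamma=\exp(\pi^nb)$ sends $\xi_1\phi^n(f)$ to $\xi_1\phi^n(\xi_{(\gamma-1)/\pi^n}\exp(\pi^nb\nabla)f)$.
By \eqref{U} with $a=\Omega b$, this is $\xi_1\phi^n(\xi_b\diamond f)$.
So $\diamond$ extends the action of the distribution algebra of $\Gamma_n$.
As $\diamond$ is close to the usual multiplication, $(f_i)$ is also a basis for $\diamond$.
The extension is unique by continuity, so the modules glue.
\end{proof}

For $J=[\rho,\rho^{1/q}]$ and $S=\{\rho^{1/q}\}$, let $C_J(D)$ be the Koszul complex of $Z$ on $[\phi-1:D^J\to D^S]$.

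\begin{Prop}\label{boundary}
\begin{enumerate}
\item If $\rho$ is close enough to $1$, then $C_J(D)$ computes $\RG(D)$.
\item Near the boundary of $\cW$ we have $\RG(\Dfm D)\cong P(D)[-1]$, by the map $(v,v')\mapsto(1-\phi\psi)\psi^kv\bmod Z$ for $k\gg0$.
The same neighbourhood works for all the twists $D(\mu_\lambda)$.
\end{enumerate}
In particular, $\RG(D)$ has Euler characteristic $-r$.
\end{Prop}
\begin{proof}
(1) Put $\rho_k=\rho^{1/q^k}$, and form the same complex from $\phi-1:D^{[\rho,\rho_k]}\to D^{[\rho_1,\rho_k]}$.
Restriction from $k+1$ to $k$ is injective.
On its cokernel $\phi$ is zero and $1$ is bijective, by Mayer--Vietoris.
The transition maps have dense image, so $C_J(D)$ is quasi-isomorphic to the complex for $[\rho,1)$.
Next consider the cokernel of restriction from $[\rho,1)$ to $[\rho_1,1)$.
There $1$ is zero, and $\phi$ is injective with cokernel $(D^{[\rho_2,1)})^{\psi=0}/(D^{[\rho_1,1)})^{\psi=0}$.
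On this space $Z$ is invertible by Proposition \ref{P}.

(2) Fix $J$ and a large $n$. For $I=J$ or $S$, and $N>n$, we have
\begin{equation}\label{dec}
D^{I_N}=\phi^{N-n}(D^{I_n})\oplus\bigoplus_{n<i\le N}\phi^{N-i}\big((D^{I_i})^{\psi=0}\big).
\end{equation}
The first summand is a module over $\cO(\cB)$, for an affinoid $\cB$ independent of $N$.
The $i$-th is a module over $\cO(V_i(I))$.
Let $\cA$ be an affinoid in the interior of $V_j(J)$, with $j$ so large that $\cA\cap\cB=\emptyset$.
On $\Dfm D$ over $\cA$, the operator $Z$ acts on each summand as the function $(z,y)\mapsto Z_y(z)$, which defines the diagonal.
So it is invertible on all summands except the one with $I=J$ and $i=j$.
There it is injective with cokernel $P(D)|_{\cA}$.

By (1) for $J_N$, this gives the isomorphism over $\cA$, with $k=N-j$.
It does not depend on $k$, because $(1-\psi)v=Z\psi v'$.
Two choices of $J$ cover a neighbourhood of the boundary.
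The decomposition \eqref{dec} is unchanged by unramified twists.
\end{proof}

\section{Big exponential maps and the construction of $\eps$}\label{3}

We first trivialize $\det P(D)$, and then extend the trivialization over $\cW$.
In this section $D$ is of character type and $e$ is a basis of $\cL(D)$.

\subsection{A determinant for the deformed multiplication}

For sections $f$ of $D$ and $g$ of $D^*$, put $B(f,g)=\sum_k(-\partial)^k\big(\langle U_kf,g\rangle/dt\big)$.
Integration by parts gives $\{\lambda\diamond f,g\}=\Res(\lambda B(f,g)\,dt)$.

\begin{Prop}\label{det}
Let $I$ contain the radius of a zero of $t$.
There is a convergent series $d_e:(D^I)^r\to\cO_A(I)[[\hbar]]$ which is alternating and $\diamond$-multilinear, with $d_e(f_1,\dots,f_r)e\equiv f_1\wedge\dots\wedge f_r\bmod\hbar$.
It is given by a universal formula, invariant under $(t,\hbar)\mapsto(\pi t,\pi\hbar)$, and has the following properties.
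\begin{enumerate}
\item[(a)] For an exact sequence $0\to D_1\to D\to D_2\to0$, and tuples $f_1$ in $D_1$ and $f_2$ in $D$, we have $d_{e_1\otimes e_2}(f_1,f_2)=d_{e_1}(f_1)\,d_{e_2}(\bar f_2)$.
\item[(b)] Replacing $\nabla$ by $\nabla+h$ replaces $d_e$ by $e^{-\hbar h\partial}d_e$.
\item[(c)] On a modification $D'$ of rank $k$, we have $d_e=\hbar^kQ(t/\hbar)\,d_{t^ke}$.
\item[(d)] Put $e^*=e^\vee dt^{\otimes r}$, and let $d^-$ be defined with $-\hbar$. Then $\det(B(f_i,g_j))=d_e(f)\,d^-_{e^*}(g)$.
\end{enumerate}
\end{Prop}
\begin{proof}
\emph{The formula.}
We first invert $t$ and $\hbar$. Put $z=t/\hbar$ and $s=z+\nabla$.
For sections of two modules with connection, define
\[ f*g=\sum_{k\ge0}\frac{(\hbar t)^k}{k!}\,\partial^kf\otimes\partial^kg=\sum_{k\ge0}\frac{k!}{z^k}\binom{\nabla}{k}f\otimes\binom{\nabla}{k}g. \]
This product is commutative, with unit $1$.
It is associative, because this can be tested on exponentials and $e^{at}*e^{bt}=e^{(a+b+\hbar ab)t}$.
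Since $z*f=sf$, it is bilinear for $s$.
The inverse $s^{-1}=\hbar(t+\hbar\nabla)^{-1}$ raises the $\hbar$-adic order.

Let $S_m$ be the polynomial with $S_m(h)=\sum_{0\le j<h}j^m$ for $h\in\Z_{\ge0}$, and put
\[ g_h(s)=\exp\Big(-\sum_{m\ge1}\frac{S_m(h)}{ms^m}\Big). \]
Let $h_1,\dots,h_r$ be the weights of $D$ and $H$ their sum.
By symmetry, $G=g_H/\prod g_{h_i}$ lies in $1+s^{-1}A[[s^{-1}]]$.
Let $\Lambda(f_1,\dots,f_r)$ be the image of $G(s)(f_1*\dots*f_r)$ in $(\det D^I)[1/t][[\hbar]]$.
It is alternating, and multilinear for $t+\hbar\nabla$.
We shall show that it has no poles, and then define $d_e$ by $d_e(f)\diamond e=\Lambda(f)$.

\emph{The split case.}
Consider a free module over $\mathbf{C}[[t]]$ with a basis satisfying $\nabla e_i=h_ie_i$, and let $e=e_1\wedge\dots\wedge e_r$.
We claim that
\[ e_1*\dots*e_r=G(s)^{-1}(e_1\otimes\dots\otimes e_r). \]
The coefficients of both sides are polynomials in the $h_i$.
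So we may take $h_i\in\Z_{\ge0}$ and $e_i=z^{h_i}$.
As $(s-h)z^h=z^{h+1}$, we have $z^h=s^hg_h(s)\cdot1$, and the claim follows by bilinearity.

Thus $\Lambda(e_1,\dots,e_r)=e$.
The $e_i$ are a basis for $\diamond$, and $\Lambda$ is $\diamond$-multilinear by $t$-adic continuity.
Hence $\Lambda$ has no pole, and $d_e$ is the determinant for $\diamond$ in the basis $(e_i)$.

This makes (b) clear, and also (a) when $D_1$ is spanned by some of the $e_i$.
It gives (c) when $D'$ is spanned by $te_1,\dots,te_k,e_{k+1},\dots,e_r$, since $te_i=(t-\hbar h_i)\diamond e_i$.
For (d), the residue formula with $\lambda\in\mathbf{C}((t))$ shows that $B$ is bilinear for the two deformed multiplications.
Moreover $B(e_i,e_j^\vee dt)=\delta_{ij}$, because $U_ke_i/e_i$ is a polynomial in $t$ of degree at most $k/2$.

\emph{The general case.}
The absence of poles, the multilinearity and (a)--(d) can be checked in the completions $A[[t]]$ at the zeros of $t$.
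Choose there a basis with wedge $e$, adapted to $D_1$ and $e_1$, or to $D'$, when these occur.
Each assertion becomes a set of polynomial identities over $\Q$ in the Taylor coefficients of the arguments and of the matrix of $\nabla$.
This matrix ranges over a linear space which contains the constant diagonal matrices.
By Zariski density, we may assume that its coefficients are complex and that its constant term has eigenvalues distinct modulo $\Z$.
Then we are in the split case.

\emph{Convergence.}
We have $\Lambda=\sum(\hbar/t)^m\Lambda_m$.
Here $\Lambda_m$ is a polynomial of degree $O(m)$ in the operators $\nabla$ on the $r$ factors, with coefficients of norm $e^{O(m)}$.
Multiplication by $t$ on $\det D^I$ is injective with closed image, so division by $t^m$ costs another factor $e^{O(m)}$.
Thus $\Lambda$ is convergent, and so is the inverse of $\lambda\mapsto\lambda\diamond e$.
\end{proof}

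We define $\mathbf d_e:\det P(D)\isom\cO$ over $V_n(I)$, for $n\gg0$, by
\[ \xi_1\phi^n(f_1)\wedge\dots\wedge\xi_1\phi^n(f_r)\longmapsto\delta_D(\pi)^n\,d_e(f_1,\dots,f_r)|_{\hbar=\hbar_n}(Z_n). \]
These maps glue, because rescaling gives $d_e(\phi f)|_{\hbar_n}=\delta_D(\pi)\,\phi(d_e(f)|_{\hbar_{n+1}})$.
By Proposition \ref{boundary}, we can define a generator $\tau_D(e)$ of $\cH^{\Iw}(D)$ near the boundary by
\[ \mathbf d_e(\tau_D(e))=(1-q^{-1})^r\,\delta_D(-1)\,\sigma_{-1}^r. \]
It commutes with base change, and it is multiplicative by (a).
By (b), for any character $y$ of $\Gamma$, the value of $\tau_{D(y)}$ at $zy$ is the value of $\tau_D$ at $z$.
By (c), a modification satisfies
\begin{equation}\label{mod}
\det(i)\,\tau_{D'}(t^ke)=(-\Omega)^{-k}Q(w)\,\tau_D(e).
\end{equation}

\subsection{Extension over weight space}

\begin{Theo}\label{extend}
The section $\tau_D(e)$ extends uniquely to a generator of $\cH^{\Iw}(D)$ on $\Sp A\times\cW$.
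\end{Theo}
\begin{proof}
Let $\cB=\{|Z_m|\le\rho\}$ be large. It is a union of closed discs, stable under translation by $\chi$.

We first show that, for $D'=tD$, the map $Q(w)^{-1}\det(i)$ is an isomorphism over $\cB$.
(Compare the theorem $\delta(D)$ of \cite{Nak14}.)
Use $C_J$, where $J$ contains the radius $|u_n|$ in its interior and $n\gg0$.
Then $D^J/t$ is induced from the representation of $\Gamma_n$ on the fibre $D_{u_n}$.
By Shapiro's lemma, the cone of $i$ is the Koszul complex of $Z_n$ on $D_{u_n}\hot\cO(\cB)$.
Up to $\phi$, this Banach module does not depend on $n$.
So for $n\gg0$ the operator $Z_n$ acts on it as a unit times $\nabla-w$.
The determinant of $\nabla-w$ is $\pm Q(w)$, which proves the assertion by \cite{KM76}.

Locally on $\Sp A$, write $\tau_D(e)$ as $f$ times a generator over $\cB$, where $f$ is a unit on the boundary circles of $\cB$.
For $\gamma\in\Gamma$, viewed as a function on $\cW$, put
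\[ R_D(\gamma)=\Res(\gamma\,df/f)\in A, \]
summing over these circles.
This does not depend on the choices, and it commutes with base change.
By \eqref{mod} and the first step, $R_{tD}=R_D$.
By translation, $R_{D(\chi)}(\gamma)=\chi(\gamma)R_D(\gamma)$.
Now $tD\cong D(\chi\mu_\pi)$.
So the analytic function $R(\lambda)=R_{D(\mu_\lambda)}(\gamma)$ on $\Sp A\times\Gm$ satisfies
\[ \chi(\gamma)R(\pi\lambda)=R(\lambda). \]
For $\gamma\ne1$, all its Laurent coefficients vanish. By continuity $R_D=0$.

By density, $df/f$ extends over $\cB$.
Let $z$ be a coordinate on one of the discs.
Locally on $\Sp A$, the unit $f$ has a dominant Laurent term.
Successive approximation gives the usual factorization $f=z^kf^+f^-$, where $f^+$ is a unit on the disc and $f^-$ is a unit on the complementary disc with $f^-(\infty)=1$.
Then $k\,dz/z+df^-/f^-=0$, so $f=f^+$.
\end{proof}

We define $\eps(D)(e)$ as the value of $\tau_D(e)$ at the trivial character.
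By the properties of $\tau$, this is a system, and $\eps^{\Iw}(D)(e)=\tau_D(e)$.
The identity \eqref{mod} extends to $\cW$, which gives the following.

\begin{Coro}\label{Exp}
For every modification, $\Exp(D',D)$ is an isomorphism, and it carries $\eps^{\Iw}(D')$ to $\eps^{\Iw}(D)$.
\end{Coro}

\subsection{Duality}

\begin{Prop}\label{dual}
Replacing $\Omega$ by $a\Omega$, with $a\in\Gamma$, multiplies $\eps(D)(e)$ by $\delta_D(a)^{-1}$.
If $\eps^-$ is the system for $-\Omega$, then Tate duality pairs $\eps(D)(e)$ and $\eps^-(D^*)(e^*)$ to $\pm((1-q^{-1})/\Omega)^r$.
The sign depends only on $r$ and on the sign conventions for the pairing.
\end{Prop}
\begin{proof}
The automorphism $\sigma_a$ of $D$ carries the construction for $\Omega$ to that for $a\Omega$.
It acts trivially on $\RG(D)$, and by $\delta_D(a)$ on $e$. This proves the first assertion.

For the second, it suffices to compute the pairing over an affinoid $\cA$ as in the proof of Proposition \ref{boundary}.
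Let $(v,v')$ be a cocycle, and $(\tilde v,\tilde v')$ a cocycle of the dual $\psi$-complex.
Up to sign, they pair to $\{v',\tilde v\}-\{v,\tilde v'\}$.
On the two boundary circles of $J_N$ the operator $Z$ is invertible, and $v'=(\phi-1)Z^{-1}v$.
By adjunction, the pairing is the difference of the values of $\{Z^{-1}v,\tilde v\}$ on these two circles.

This difference is invariant under $\phi$, and depends only on $v$ and $\tilde v$ modulo $Z$ over $J_N$.
So it is enough to compute it for $v=\xi_1\phi^jf$ and $\tilde v=\xi_{-1}\phi^jg$.
Then $\{\sigma_a\lambda(Z_j)v,\tilde v\}$ is $\Res(\lambda B(f,g)dt)$ for $a=1$, and $0$ for $a\notin\Gamma_j$.
Hence, for any function $\mu$ on the boundary circles of $V_j(J)$,
\[ \{\mu v,\tilde v\}=\hbar_j[\Gamma:\Gamma_j]^{-1}\Res\big(\mu\,B(f,g)(Z_j)\,dw\big). \]
Take $\mu=1/Z_y$.
By the residue theorem, the pairing at $y$ is $\pm\hbar_j[\Gamma:\Gamma_j]^{-1}B(f,g)(Z_j(y))$.
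We conclude by Proposition \ref{det}(d), since $\delta_D\delta_{D^*}=(x|x|)^r$.
\end{proof}

\section{Interpolation formula for local $\eps$-isomorphisms}\label{4}

We state the formula in \ref{41}, and prove it in the next three subsections.

\subsection{Statement of the formula}\label{41}

De Rham modules are understood to be defined over a finite extension $L$ of $F$, which we enlarge freely.
For $n\gg0$, let $\widehat M_n$ be the completion of $M$ along the $\Gamma$-orbit of $u_n$, and $\iota_n$ the map to it.
We have $\ddr(M)=\widehat M_n[1/t]^\Gamma$, with transition maps $\phi$.
It has a basis $(\alpha_i)$ such that $(t^{h_i}\alpha_i)$ is a basis of $\widehat M_n$, where the $h_i$ are the weights. Put $H=\sum h_i$.

We use the classification of de Rham modules (\cite{Ber08}, with \cite{Ber16} and \cite{Poy20}).
Such a module amounts to a Weil--Deligne representation $W(M)$ and an arbitrary filtration on $\ddr(M)$.
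The correspondence is exact, and changing the filtration changes $M$ inside $M[1/t]$.
For a smooth character $\eta$ we have $W(\cR(\eta x^k))=\eta$.

The exponential maps of \cite[\S5]{MSVW} are given as follows, up to normalization.
We have $\exp(\alpha)=[Zv,(\phi-1)v]$ if $v\in M[1/t]$ and $\iota_nv-\alpha\in\widehat M_n$ for $n\gg0$.
We have $\exp^*[v,v']=\alpha$ if $\iota_nv-\alpha\in Z\widehat M_n$.

Call $M$ \emph{generic} if $W(M)$ has no inertia invariants. This is weaker than the condition of that name in \cite{IN23}.
In this case $H^0(M)=H^2(M)=0$, and the fundamental exact sequence reads
\[ 0\to\ddr(M)/\mathrm{Fil}^0\xrightarrow{\exp}H^1(M)\xrightarrow{\exp^*}\mathrm{Fil}^0\ddr(M)\to0. \]
Put $b_i=-\exp(\alpha_i)$ if $h_i>0$, and choose $b_i$ with $\exp^*(b_i)=\alpha_i$ otherwise.
Then $\theta_M(\bigwedge b_i)=\bigwedge\alpha_i$ defines a canonical isomorphism $\cH(M)\isom\det\ddr(M)$, multiplicative in exact sequences.
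For $\alpha\in\det\ddr(M)$, write its germ at $u_n$ as $\ev_e(\alpha)\,\phi^n(t^{-H}e)$, with $\ev_e(\alpha)\in K$.
Put $\Gamma^*(h)=(h-1)!$ for $h>0$, and $\Gamma^*(h)=(-1)^h/(-h)!$ for $h\le0$.

\begin{Theo}\label{formula}
For every generic de Rham module $M$,
\[ \ev_e\theta_M(\eps(M)(e))=\frac{\prod_i\Gamma^*(h_i)}{\Omega^H\,\eps(W(M),\Psi)}. \]
\end{Theo}

To pass to all de Rham modules, we use three properties of $\eps^{\dR}$ from \cite[\S\S7--8]{MSVW}, or from \cite{Nak17a} in the cyclotomic case.
It is multiplicative in exact sequences.
For generic $M$, by definition, $\ev_e\theta_M(\eps^{\dR}(M)(e))$ is $\eps(W(M),\Psi(a_0\,\cdot))^{-1}$ times a factor depending only on the weights; here $a_0\in F^\times$ records the convention for the additive character.
In rank one, it is interpolated by a trivialization of $\Delta^{\Iw}(M)$.

\begin{Coro}\label{dR}
There is $\kappa\in K^\times$ such that $\eps^{\dR}(M)=\kappa^r\delta_M(a_0)^{-1}\eps(M)$ for all de Rham $M$.
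\end{Coro}
\begin{proof}
The ratio $\delta_M(a_0)\eps^{\dR}(M)/\eps(M)$ is multiplicative.
For generic $M$ it depends only on the weights, by Theorem \ref{formula}.
Along the deformation of a rank one module it is a unit on $\cW$, hence constant by Lemma \ref{functions}(1).
So it has the same value $\kappa$ on all de Rham modules of rank one.
By comparison with direct sums, it is $\kappa^r$ on generic modules.
Every de Rham module is a successive extension of modules of these two kinds.
\end{proof}

Let $\nu(M)$ be the left side of Theorem \ref{formula} divided by the right side.

\subsection{Modifications and the rank one case}

\begin{Lemm}\label{nuW}
The number $\nu(M)$ is a multiplicative function $\nu(W)$ of the semisimplification $W$ of $W(M)$.
For each $W$ there is $m\in\Z$ with $\nu(W\otimes\mu_\lambda)=\lambda^m\nu(W)$.
\end{Lemm}
\begin{proof}
Multiplicativity is clear.
For the first assertion it remains to treat the modification $M'\subset M$ which replaces one weight $h_1$ by $h_1+1$.
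We follow \cite[\S4.4]{IN23}. By \eqref{mod},
\[ \det(i)\,\tau_{M'}(te)=\Omega^{-1}(h_1-w)\,\tau_M(e). \]
If $h_1\ne0$, then $i$ identifies $\theta_{M'}$ with $\theta_M$, and $\Gamma^*(h_1+1)=h_1\Gamma^*(h_1)$. So $\nu(M')=\nu(M)$.

If $h_1=0$, then $\nabla$ maps $M$ to $M'$.
It induces a map $j$ on the cohomology of the deformations, with $ij=w$.
Write $b_1=[v,v']$ and $\iota_nv=\alpha_1+Zv_n$.
Then $\iota_n((\nabla/Z)v)=\alpha_1+\nabla v_n$, and $\nabla v_n\in\widehat M'_n$.
So $j(b_1)=\exp_{M'}(\alpha_1)=-b_1'$.
We may take $b_l=i(b'_l)$ for $l\ge2$.
Lift $b_1,b'_2,\dots,b'_r$ to the deformations near the trivial character.
We see that $-\det(i)/w$ specializes to $\bigwedge b'_l\mapsto\bigwedge b_l$.
As $\Gamma^*(1)=\Gamma^*(0)$, again $\nu(M')=\nu(M)$.

For the last assertion we may assume that all weights are $\le0$, so that $\theta_M=\det\exp^*$.
Consider the set of $\lambda\in K^\times$ for which $M(\mu_\lambda)$ has $H^0\ne0$, or $H^2\ne0$, or $\exp^*$ not bijective.
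It is Zariski closed, is stable under $G_L$, and has no algebraic point.
The orbit of a transcendental point is infinite and compact, so the set is empty.
Thus $\nu(W\otimes\mu_\lambda)$ is the restriction of an analytic unit on $\Gm$, which is a monomial.
\end{proof}

\begin{Lemm}\label{rank1}
For a ramified character $\eta$, we have $\nu(\eta)=1$.
\end{Lemm}
\begin{proof}
By Lemma \ref{nuW}, we may take $M=\cR(\eta)$ with $|\eta(\pi)|<1$.
Put $v=\sum_{m\ge0}\phi^m(\xi_1e)$.
Then $(v,Z^{-1}(\phi-1)v)$ is a cocycle of $\Dfm M$.
Its image in $P(M)$ is $\xi_1e$, and $\mathbf d_e(\xi_1e)=1$.
By analytic continuation, $\eps(M)(e)=(1-q^{-1})\eta(-1)b$, where $b$ is its class at the trivial character.
Let $a$ be the conductor of $\eta$.
As $\exp^*b$ is the invariant part of $\iota_nv$, we get
\begin{align*}
\ev_e\exp^*b&=\frac1{[\Gamma:\Gamma_n]}\sum_{c\in\Gamma/\Gamma_n}\sum_{m\ge0}\eta(c\pi^{m-n})\Psi(c\pi^{m-n})\\
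&=\frac1{[\Gamma:\Gamma_a]}\sum_{c\in\Gamma/\Gamma_a}\eta(c\pi^{-a})\Psi(c\pi^{-a})=\frac{\eta(-1)}{(1-q^{-1})\,\eps(\eta,\Psi)}.\qedhere
\end{align*}
\end{proof}

\subsection{Proof for induced modules}

Let $E/F$ be finite. We mark the Lubin--Tate data of $E$ by a subscript, and take $L\supset E$ Galois over $F$.
Let $X=\Sp A$ be an $L$-affinoid in the character variety of $\cO_E^\times$.
Let $\delta:G_E\to A^\times$ be the universal character composed with $\chi_E$, with basis $\mathbf v$ and weight $w$.
Put $V=\Ind_E^F\delta$.
We use the period rings $\Bt^J$ of \cite{Ber16}, and put $H_F=\ker\chi_F$.

\begin{Lemm}\label{family}
There is a family $D$ over $A$ such that $D^J$ and $V$ become isomorphic over $\Bt^J\hot_FA$, compatibly with $\phi$ and $G_F$.
It is of character type, with $\cL(D)=(\widehat{F^{\mathrm{ur}}}\hot_F\det V)^{H_F}$.
\end{Lemm}
\begin{proof}
Call a vector \emph{good} if it is fixed by an open subgroup of $H_F$ and is locally $F$-analytic.
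By \cite[\S4]{Ber16}, the good vectors of $\Bt^J$ are the union of the closed subrings $\phi^{-m}(\cR_{F'}^{J_m})$.
Here $F'/F$ is finite, and $\cR_{F'}$ is the corresponding finite \'etale extension of the Robba ring.
This union is dense.

On an open subgroup we have $\delta=\exp(w\ell)$, with $\ell=\log\chi_E$.
The unipotent representation of rank two defined by $\ell$ is $F$-analytic, hence overconvergent \cite[Theorems C, D]{Ber16}.
So there is $z\in\Bt^J\otimes_FL$ such that $g\mapsto gz-z+\ell(g)$ is zero on $H_F\cap G_E$ and locally $F$-analytic.
After subtracting a good vector and shrinking the group, we may assume that $\exp(wz)$ converges.
Then $\exp(wz)\mathbf v$ is good, and its translates form a basis of $\Bt^J\hot_FV$.

In this basis the matrices of $\phi$ and $G_F$ have good entries.
By the cocycle relation, these have a common radius of analyticity.
By Baire's theorem, they are defined over a single ring $\phi^{-m}(\cR_{F'})\hot A$.
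We apply $\phi^m$, use Galois descent from $F'$ to $F$, and glue the pullbacks by the powers of $\phi$.
Finally, $\det V$ is unramified on $H_F$.
So the stated module $\cL(D)$ is invertible, and its elements are good.
\end{proof}

Let $t_F\in\bdr^+$ be the period of $u$.

\begin{Lemm}\label{period}
If $\Psi_E=\Psi\circ\Tr_{E/F}(\beta\,\cdot)$, then $\Omega_Et_E\equiv\beta\,\Omega t_F\bmod\mathrm{Fil}^2$.
\end{Lemm}
\begin{proof}
Fix a generator $t_0$ of $\Z_p(1)$, with additive character $\Psi_0$, and write $\Psi=\Psi_0\circ\T_{}\,$ as $\Psi_0\circ\Tr_{F/\Qp}(b\,\cdot)$.
It suffices to prove $\Omega t_F=bt_0$ in $\Cp(1)$, and to apply this to $E$ as well.
In $T_p(\mathrm{LT})\otimes\Cp$, take the component of $u$ on which $F$ acts by its inclusion in $\Cp$.
By the Hodge--Tate decomposition it is $t_F\partial\in\mathrm{Lie}(\mathrm{LT})\otimes\Cp(1)$ \cite[\S5]{Fon82}.
The inclusion of this summand is functorial for homomorphisms over $\cO_{\Cp}$.
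As $\xi_1$ has derivative $\Omega$, it sends this component to $\Omega t_F$.
But it sends $au$ to $\Tr(ab)t_0$ for all $a\in\cO_F$, so it sends this component to $bt_0$.
\end{proof}

\begin{Prop}\label{induced}
The number $\nu(\Ind_E^F\eta)$ is the same for all ramified characters $\eta$ of $E^\times$.
\end{Prop}
\begin{proof}
Take $X$ large, and such that $X_K$ meets each component in a closed disc.
We first find a meromorphic function $f$ on $X_K$ such that
\begin{equation}\label{mero}
f(\delta)=\nu(\Ind\eta)
\end{equation}
for all but finitely many points $\delta=\eta x^k$ of $X$ with $\eta$ ramified and $k\le0$.
At such a point the weights of $V$ are $(k,0,\dots,0)$.
We freely remove finitely many points from $X_K$, so that all the cohomology modules below are free and commute with specialization \cite{Pot13}.

\emph{Comparison of cohomology.}
The sequence $0\to F\to\Bt^J\xrightarrow{\phi-1}\Bt^S\to0$ is exact, and it remains so after completed tensor product with $V_K$.
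For a cocycle $(v,v')$ of $D_K$, choose $\tilde v$ with $(\phi-1)\tilde v=v'$.
Then $g\mapsto\frac{g-1}{Z}v-(g-1)\tilde v$ is a cocycle of $G_F$ with values in $V_K$.
Doing the same over $E$ and using Shapiro's lemma, we get $A_K$-linear maps
\[ H^1(D_K)\longrightarrow H^1(G_F,V)\otimes_AA_K\longleftarrow H^1(\cR_E(\delta)_K), \]
where the right side refers to the Lubin--Tate theory of $E$.
At algebraic points they are the inclusions of the $F$-analytic and the $E$-analytic extension classes \cite{BF17}, \cite[\S4]{MSVW}.
So the second image lies in the first.
Let $b_1$ be the class $\eps_E(\cR_E(\delta))(\mathbf v)$, and complete it to a basis $b_1,\dots,b_r$ of $H^1(D_K)$.

Both dual exponential maps are identity components of Kato's.
Indeed, $\exp^*b=\alpha$ means that $b=\alpha\log\chi_F$ in $H^1(G_F,\bdr^+\otimes_FV_\delta)$, and $\log\chi_F$ is cohomologous to $\log\chi_{\mathrm{cyc}}$ in $\bdr^+$.
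The same holds for $E$.

\emph{The other embeddings.}
Over $G_L$ we have $V=A\mathbf v\oplus V'$, where $V'$ is the sum of the other conjugates of $\delta$.
The corresponding conjugates of $\ell$ are coboundaries in $\Cp$ \cite[\S1]{Ber16}.
As in Lemma \ref{family}, $\Cp\hot_LV'$ thus has a basis fixed by an open subgroup $G'$.
By Tate's theorem, its first cohomology is $(\Cp\hot_LV')^{G'}\log\chi_{\mathrm{cyc}}$.
This defines an $A_K$-linear map $\mathfrak s:H^1(G_F,V)\otimes A_K\to V'_K$.
Since $b_1$ is $E$-analytic, $\mathfrak s(b_1)=0$.

Now specialize to $\delta=\eta x^k$, and project from $\bdr\otimes_FV_\delta$ to $\bdr\otimes_LV_\delta$.
The $V'$-component of $\exp^*b_i$ reduces to $\mathfrak s(b_i)$, and its $\mathbf v$-component lies in $\mathrm{Fil}^{-k}$.
By Lemma \ref{rank1} for $E$, the leading term of the latter for $i=1$ is $\Gamma^*(k)\eps(\eta,\Psi_E)^{-1}(\Omega_Et_E)^{-k}\mathbf v$.
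Taking leading terms in the determinant, we obtain in $\det V_K$
\[ \ev_e\theta(b_1\wedge\dots\wedge b_r)\,e=\frac{\Gamma^*(k)}{\eps(\eta,\Psi_E)}\Big(\frac{t_F}{\Omega_Et_E}\Big)^k\,\mathbf v\wedge\mathfrak s(b_2)\wedge\dots\wedge\mathfrak s(b_r). \]
The wedge on the right, the image of $e$, and the ratio $\eps(D_K)(e)/\bigwedge b_i$ are meromorphic in $\delta$.
By Lemma \ref{period}, the bracket is $(\beta\Omega)^{-1}$.
By inductivity in degree zero, $\eps(\eta,\Psi_E)$ is a constant times $\eta(\beta)\,\eps(\Ind\eta,\Psi)$.
Since $\eta(\beta)\beta^k=\delta(\beta)$ is analytic, \eqref{mero} follows.

\emph{Conclusion.}
Let $\eta$ be ramified with $\eta(\pi_E)=1$, and take $X$ containing all the points $\eta\chi_E^k$.
By Lemma \ref{nuW}, $f(\eta\chi_E^k)=\lambda^{mk}\nu(\Ind\eta)$ for almost all $k\le0$.
Here $m$ is the exponent attached to $\Ind\eta$, and $\lambda$ is a root of $\pi_E^{-1}$.
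Choose $k_0$ such that $f$ is regular and nonzero at $\eta\chi_E^{k_0}$.
Let $k$ tend to $k_0$ in $\widehat{\Z}$ and to $-\infty$ in $\mathbf R$.
Taking absolute values gives $m=0$.
The points $\eta\chi_E^k$ form an infinite set in each disc, so $f$ is the constant $\nu(\Ind\eta)$.
Any two such $\eta$ lie in a common $X$.
Since $m=0$, unramified twists do not change the value either.
\end{proof}

\subsection{Proof for the general case}

Put $\nu=1$ on unramified characters, and extend $\nu$ to the Grothendieck group of representations of the Weil group.
It is $1$ on all characters.
Let $\nu_E$ be the constant of Proposition \ref{induced}.
We claim that $\nu(\Ind_E^F\eta)=\nu_E$ for unramified $\eta$ too.

If $E/F$ is unramified, a character restricted from $F$ induces a sum of characters, so both sides are $1$.
It remains to pass from $E$ to a totally ramified extension $E'$ with no intermediate field.
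We use an argument of Uchida and van der Waall.
The Galois group of the Galois closure of $E'/E$ is solvable and primitive.
So it is a semidirect product $N\rtimes G_0$, with $N$ abelian and $G_0$ fixing $E'$.
Decomposing the functions on $N$ into characters gives
\[ \Ind_{E'}^E1=1\oplus\bigoplus_i\Ind_{E_i}^E\eta_i \]
for some characters $\eta_i$.
They are ramified, because the inertia invariants of the left side have dimension one.
Twist by a character $\eta$ of $E^\times$ which is either unramified or of large order on inertia. In both cases
\[ \nu(\Ind_{E'}^F\eta)=\nu(\Ind_E^F\eta)\prod_i\nu_{E_i}, \]
which proves the claim for $E'$.

Virtual representations of degree zero are generated by the differences $\Ind_E^F(\eta-\eta')$ \cite[(2.3.1)]{Tat79}.
Hence $\nu=1$, and Theorem \ref{formula} is proved.\qed

\section{Rigidity of local $\eps$-isomorphisms}\label{5}

\subsection{Statement of main result}

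An \emph{invariant} is a rule which attaches an element $c(D)\in A^\times$ to each family of character type, is compatible with isomorphisms and base change, and is multiplicative in exact sequences.
It is \emph{normalized} if it is $1$ in rank one.
The ratio of two systems is an invariant.
So the next theorem, with Corollary \ref{Exp}, Proposition \ref{dual} and Corollary \ref{dR}, proves the theorem of the introduction.

\begin{Theo}\label{rigid}
\begin{enumerate}
\item Every invariant is the product of a normalized one and of $\kappa^r\delta_D(a)$, for a unique $(\kappa,a)\in K^\times\times F^\times$.
\item A normalized invariant $c(D)$ is locally constant on $\Sp A$, even if $A$ is not reduced. It is unchanged by modifications.
\item A normalized invariant is $1$ on trianguline modules and on de Rham modules.
In the cyclotomic case, it is $1$ on all modules defined over a finite extension of $\Qp$.
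\end{enumerate}
\end{Theo}

We first deduce (3) from (2).
The trianguline case follows from multiplicativity.
On de Rham modules, $c$ is a multiplicative function of the semisimplification of $W(M)$.
It is unchanged by unramified twists, since $\Gm$ is connected.
Given finite order characters $\eta,\eta'$ of $\cO_E^\times$, some $\eta\chi_E^k$ lies in the same component as $\eta'$.
By Lemma \ref{family}, $c(\Ind\eta)=c(\Ind\eta')$.
So $c=1$ by Brauer induction.

In the cyclotomic case, the slope filtration \cite{Ked08} and an unramified twist reduce us to a Galois representation.
The component of its framed deformation space contains a crystalline point \cite{BIP23}, and carries a family of $\pg$-modules \cite{BC08}.
So $c=1$ there.

We prove (1) in \ref{52}.
In \ref{53} we reduce (2) to a statement about non-resonant modules, which we prove in \ref{54}.

\subsection{Proof for rank one case}\label{52}

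\begin{Lemm}\label{P1}
If $D'_1\subset D_1$ and $D'_2\subset D_2$ are modifications with isomorphic quotients, then $c(D'_1)/c(D_1)=c(D'_2)/c(D_2)$.
\end{Lemm}
\begin{proof}
Let $p_1,p_2$ be the maps to the common quotient.
The kernels of $a_1p_1+a_2p_2$ in $D_1\oplus D_2$ form a family of character type over $\mathbf P^1_A$.
The function $c$ is constant on $\mathbf P^1_A$, and we compare $[1:0]$ with $[0:1]$.
\end{proof}

The quotient of a modification is determined by the action of $\Gamma_n$ on its fibre at $u_n$, for one large $n$.
Hence it is determined by the action of $\nabla$ on that fibre.

Put $f(\delta)=c(\cR(\delta))$, a unit on $\cT$.
By Lemma \ref{P1}, $f(\delta x)/f(\delta)$ depends only on the weight of $\delta$.
So it is constant by Lemma \ref{functions}(1), and $f(\delta)=\kappa\delta(a)$ by Lemma \ref{functions}(2).
This proves Theorem \ref{rigid}(1).

Over $K$, a modification is a chain of modifications of rank one, whose quotients have the form $\cR(\delta)/t$.
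So a normalized invariant is unchanged by modifications of modules.
Only its local constancy remains to be proved.

\subsection{Reduction to non-resonant case}\label{53}

A module is \emph{non-resonant} if no two of its weights differ by a nonzero integer.

\begin{Prop}\label{nonres}
A normalized invariant is constant on every first order deformation of a non-resonant module.
\end{Prop}

We admit this for now, and prove local constancy.
By Krull's intersection theorem, it suffices to show that $c(D)\in K$ when $A$ is a local Artinian algebra.

\begin{Lemm}\label{smooth}
Let $c$ be normalized and $A$ local Artinian.
For $n\gg0$, the product of the $c(D(\eta))$ over the characters $\eta$ of $\Gamma/\Gamma_n$ lies in $K$.
\end{Lemm}
\begin{proof}
Let $M$ be the closed fibre of $D$.

\emph{Step 1. We may assume that $\Hom(M,M(|x|\eta))=0$ for all characters $\eta$ of $\Gamma$ of finite order.}
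Choose $\delta$ whose weight is not congruent modulo $\Z$ to a weight of $M$.
Then $H^0$ and $H^2$ vanish for all subquotients of $M^\vee(\delta)$, and their modifications induce isomorphisms on cohomology.
So, for each nonzero submodule $M_1\subset M$, the map
\[ \Ext^1(M,\cR(\delta))\to\Ext^1(M_1,\cR(\delta)) \]
is onto, and its target has dimension $\operatorname{rank}M_1$.
Hence the universal extension $0\to\cR(\delta)^r\to M'\to M\to0$ splits over no such $M_1$.

A map $M'\to M'(|x|\eta)$ kills $\cR(\delta)^r$, by the weights and because $H^0(\cR(|x|\eta))=0$.
Again by the weights, its image meets $\cR(\delta|x|\eta)^r$ trivially.
The extension splits over a twist of this image, so the map is zero.
Since $H^2$ vanishes, $M'$ lifts to an extension of $D$ by $\cR_A(\delta)^r$.
We replace $D$ by this extension, which changes no $c(D(\eta))$.

\emph{Step 2. For a suitable $J=[\rho,\rho^{1/q}]$, the map}
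\[ t\End(M)^J\oplus\End(M)^S\to\End(M)^S,\qquad(g,h)\mapsto\nabla h+(1-\phi)g \]
\emph{is onto.}
Start with an interval whose endpoints are not radii of zeros of $t$, and let $J$ be its $N$-th pullback.
The cokernel is a module over $\cO(\cB')/(w)$ for some affinoid $\cB'$.
So it is a finite sum of groups $H^2(C_J(t\End(M)(\eta^{-1})))$, with $\eta$ of finite order.

Apply \eqref{dec} on the circle $S$.
It shows that $Z_\eta$ is invertible on $\End(M)^S$, and so the group vanishes, unless $\eta$ lies in an affinoid independent of $N$.
For the finitely many remaining $\eta$, and $N\gg0$, Proposition \ref{boundary}(1) applies.
The group is then dual to $\Hom(M,M(|x|\eta))=0$.

\emph{Step 3. A family over a polydisc.}
The connection $\nabla+g$ on $M^J$ commutes with the gluing map $(1+h)\phi$ if and only if
\[ \nabla h+g(1+h)-(1+h)\phi(g)=0\qquad(g\in\End(M)^J,\ h\in\End(M)^S). \]
The linear part of this equation is onto, and it has a continuous section because the spaces are of countable type.
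By the implicit function theorem, the small solutions are parametrized analytically by a ball in its kernel $\mathcal N$.
By Step 2, the map $(g,h)\mapsto g\bmod t$ sends $\mathcal N$ onto $\End(M)^J/t$.
The family $D$ gives a solution with nilpotent coefficients, hence an $A$-point of $\mathcal N$.
Choose a finite dimensional subspace of $\mathcal N$ which contains this point and surjects onto $\End(M)^J/t$.
Let $U$ be a small polydisc in it.

For $n\gg0$, the connection over $U\times J$ integrates to an action of $\Gamma_n$, which commutes with the gluing map.
Pull back by the powers of $\phi$, glue, and induce from $\Gamma_n$ to $\Gamma$.
We obtain a family $\cD$ over $U$ whose pullback to $A$ is $\bigoplus_\eta D(\eta)$.

The weights of $\cD$ are the eigenvalues of $\nabla+g$ at the zeros of $t$ in $J$, all repeated equally often.
These eigenvalues vary independently on $U$.
So $\cD\oplus(\det\cD)^{-1}$, which is of character type, is non-resonant on a nonempty open subset of $U(K)$.
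By Proposition \ref{nonres}, the function $c(\cD\oplus(\det\cD)^{-1})$ has zero differential there.
It is therefore constant on $U$.
Its pullback to $A$ is $\prod_\eta c(D(\eta))$.
\end{proof}

Now put $c_1(D)=c(tD)/c(D)$.
This is a normalized invariant, equal to $1$ on modules.
By Lemma \ref{P1}, it is unchanged by twists of finite order.
For Artinian $A$, Lemma \ref{smooth} shows that a power of the unipotent element $c_1(D)$ is $1$.
Hence $c_1=1$ over Artinian algebras, and so over all affinoid algebras.

Thus the function $\delta\mapsto c(D(\delta))$ is invariant under $x$.
For Artinian $A$ it is independent of $\delta$, by Lemma \ref{functions}(2).
Lemma \ref{smooth} now shows that a power of $c(D)$ lies in $K$, and hence so does $c(D)$.

\subsection{Proof for non-resonant case}\label{54}

We prove Proposition \ref{nonres}. Let $c$ be a normalized invariant.

\emph{Step 1. The differential of $c$ as an extension.}
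The group $H^1(\cR)$ has dimension $2$, and is spanned by the additive characters of $F^\times$.
So first order deformations of a family $D$ of character type are again of character type.
They are classified by $H^1(\End D)$, and $d\log c$ is an $A$-linear form on this group.

Suppose that $\Hom(D,D(1))=0$ on each fibre, or equivalently that $H^2(\End D)=0$.
By Tate duality, the linear form is a class $\mathfrak a(D)$ of extensions
\[ 0\to D(1)\to\cE(D)\to D\to0, \]
and this class commutes with base change.
It vanishes in rank one.

Let $\mathcal C$ be a class of families, stable under extensions, such that $\Hom(D_1,D_2(1))=0$ on fibres for all $D_1,D_2\in\mathcal C$.
The class $\mathfrak a(D_1\oplus D_2)$ is fixed by all automorphisms of $D_1\oplus D_2$.
Using scalars on each summand and multiplicativity, we see that it equals $\mathfrak a(D_1)\oplus\mathfrak a(D_2)$.
A morphism $f:D_1\to D_2$ gives a unipotent automorphism, whence
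\[ f_*\mathfrak a(D_1)=f^*\mathfrak a(D_2). \]
So $f$ and $f(1)$ extend to a map $\cE(D_1)\to\cE(D_2)$, which is unique.
Thus $\cE$ is an $A$-linear functor on $\mathcal C$.
It is exact, being an extension of two exact functors.

\emph{Step 2. A splitting of $P(\cE(M))$.}
Let $M$ be non-resonant.
On an annulus containing a zero of $t$, there is no nonzero horizontal map $M\to M(1)$.
In particular $\cE(M)$ is defined, and we must show that it splits.

Let $\delta\in\cT$, with $\delta|_\Gamma$ close to the boundary of $\cW$ and $\lambda=\delta(\pi)$ arbitrary.
By Proposition \ref{boundary}(2), we may take for $\mathcal C$ the successive extensions of $M$, $\cR(\delta)$ and $\cR(\delta x)$.
Apply $\cE$ to an extension of $\cR(\delta)$ by $M$, and pull back along the unique section $\cR(\delta)\to\cE(\cR(\delta))$.
This defines a linear section
\[ s_\delta:\Ext^1(\cR(\delta),M)\to\Ext^1(\cR(\delta),\cE(M)) \]
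of the natural map.

The construction works equally well over affinoids of $\cT$, so $s_\delta$ is analytic in $\delta$.
By Proposition \ref{boundary}(2), we obtain a section $s(\lambda):P(M)\to P(\cE(M))$ of vector bundles, analytic in $\lambda\in\Gm$.

By functoriality, $s_\delta$ and $s_{\delta x}$ commute with pullback along $\cR(\delta x)=t\cR(\delta)\subset\cR(\delta)$.
On $P(M)$ and $P(\cE(M))$, this pullback is multiplication by $t$.
Hence
\[ s(\pi\lambda)\circ t=t\circ s(\lambda). \]
So the constant term $s_0$ of the Laurent expansion of $s(\lambda)$ is a section which commutes both with $\Gamma$ and with $t$.

\emph{Step 3. A splitting of $\cE(M)$.}
Fix an interval $I$ which contains the radius of a zero of $t$, and take $n\gg0$.
Let $f:M^I\to\cE(M)^I$ be the component of $s_0$ from $\xi_1\phi^nM^I$ to $\xi_1\phi^n\cE(M)^I$.
It is a continuous $K$-linear section which commutes with $t$.
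By Proposition \ref{P}, it also commutes with $\diamond$ for $\hbar=\hbar_n$.
Since $t\,\diamond=t+\hbar_n\nabla$, it commutes with $\nabla$.

By \eqref{U}, the operator $\xi_b\,\diamond$ is the product of $\xi_b$ and an invertible convergent series in $t$ and $\nabla$.
So $f$ commutes with $\xi_b$ for all $b\in\cO_F$.
These span a dense space of functions on the open disc, so $f$ commutes with $T$.
Thus $f$ is an $\cO_K(I)$-linear horizontal section.

Such a section is unique, because $M$ is non-resonant.
Hence these sections glue as $I$ varies, and they commute with $\Gamma$ and $\phi$.
So $\mathfrak a(M)=0$.
This proves Proposition \ref{nonres}, and completes the proof of Theorem \ref{rigid}.\qed

\end{document}
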